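\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem*{problem}{Problem}

\def\R{{\mathbb R}}
\def\Prob{{\mathbb P}}
\def\Exp{{\mathbb E}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\Rad{{\mathcal R}}
\def\X{{\mathbf X}}
\def\Ind{{\mathbf 1}}
\def\eps{\varepsilon}
\def\Id{{\rm Id}}

\begin{document}

\title{Sample covariances of heavy-tailed distributions on arbitrary index sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p>2$, let $X_1,\dots,X_N$ be independent copies of a random element $X$, and let $\F$ be any class of functions with
$\Exp|f(X)|^p\leq\sigma^p$ for all $f\in\F$. We show that
$$\Exp\sup_{f\in\F}\Bigl|\frac1N\sum_{i=1}^N f(X_i)^2-\Exp f(X)^2\Bigr|
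\leq C_p\Bigl(\frac{\sigma\tau_N}{\sqrt N}+\frac1N\min\Bigl\{\tau_N^2\log\Bigl(2+\frac{\tau_N}{\sigma}\Bigr),\,\tau_*^2\Bigr\}\Bigr).$$
Here $\tau_N$ is the largest normalized Rademacher average of $\F$ over subsamples, and $\tau_*$ is its martingale counterpart.
Both parameters concern the functions themselves, and not their squares. The condition $p>2$ is necessary, and so is the logarithm
in the first bound. As a consequence, a logarithm-free Bai--Yin type estimate holds under $2+\eps$ moments for bounded random vectors
in every $2$-smooth Banach space.
\end{abstract}

\section{Introduction}

How many independent observations $X_1,\dots,X_N$ of a random vector $X$ in $\R^n$ are needed for the matrix
$\Sigma_N=\frac1N\sum_{i=1}^N X_iX_i^T$ to approximate $\Sigma=\Exp XX^T$? The answer depends on the directions in which
the two quadratic forms are compared. Taking all unit vectors leads to the spectral norm. Taking sparse vectors or matrices of low rank
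leads to restricted isometries, and taking the unit ball of a dual space leads to covariance operators in Banach spaces.
To treat all of these together, let $X$ take values in a measurable space $\Omega$, let $\F$ be a class of real measurable functions
on $\Omega$, and put
$$\Delta_N(\F):=\Exp\sup_{f\in\F}\Bigl|\frac1N\sum_{i=1}^N f(X_i)^2-\Exp f(X)^2\Bigr|.$$
Expected suprema over infinite classes are understood as suprema over finite subclasses.

For the spectral norm, much is known under weak assumptions. Rudelson's inequality \cite{R99} needs only a bound on $\|X\|$,
and loses a logarithm. The logarithm was removed for log-concave distributions in \cite{ALPT10}, and under successively weaker tail
conditions in \cite{SV13,MP14,GLPT17}. Tikhomirov \cite{T18} assumed only that $X$ is centered and isotropic, and that its
one-dimensional marginals have bounded moments of some order $p>2$. He proved that, with probability at least $1-1/n$,
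\begin{equation}\label{eq: tikh}
\|\Sigma_N-\Id_n\|_{2\to2}\lesssim\frac1N\max_{i\leq N}\|X_i\|^2+\Bigl(\frac nN\Bigr)^{1-2/p}\log^4\frac Nn
+\Bigl(\frac nN\Bigr)^{1-2/\min(p,4)},
\end{equation}
and asked whether the rate $\sqrt{n/N}$ holds for $2<p<4$ when $\|X\|\leq C\sqrt n$.
For $p>4$, dimension-free versions of \eqref{eq: tikh} are given in \cite{AZ26,JMSW24}.
The proofs are Euclidean: they work with the inner products $\langle X_i,X_j\rangle$ or with Gaussian smoothing.

For other index sets, the available estimates either require light tails or lose logarithms.
Generic chaining gives sharp bounds for subgaussian classes \cite{MPT07,D15,KL17}. Its extension in \cite{M16}
involves moments of the increments whose order grows with the complexity of the class.
The contraction principle \cite{LT91} applies to all bounded classes. However, it multiplies the Rademacher average by
$\sup_f\|f\|_\infty$, and in the Euclidean problem this yields only $n/\sqrt N$.
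The sup-norm can be traded for the $L_2$-norm at the cost of powers of $\log N$. This was done by Gu\'edon and Rudelson \cite{GR07}
for uniformly convex index sets, and by Srebro, Sridharan and Tewari \cite{SST10} for general classes.

We show that, for an arbitrary class, the sup-norm can be traded for the $L_p$-norm, for any $p>2$, with no loss in the leading term.
Throughout, we assume that
\begin{equation}\label{eq: moment}
\Exp|f(X)|^p\leq\sigma^p\quad\mbox{for all }f\in\F.
\end{equation}
Let $\eps=(\eps_i)_{i\leq N}$ be independent random signs, independent of $\X:=(X_i)_{i\leq N}$. For $x\in\Omega^N$, define
$$\tau(x):=\max_{\emptyset\neq I\subset[N]}\frac{1}{\sqrt{|I|}}\,\Exp_\eps\sup_{f\in\F}\Bigl|\sum_{i\in I}\eps_if(x_i)\Bigr|,
\qquad \tau_N:=\bigl(\Exp\,\tau(\X)^2\bigr)^{1/2}.$$
For the Euclidean ball, $\tau(x)=\max_i\|x_i\|$. The ratio $\tau_N^2/\sigma^2$ thus plays the role of the dimension.

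\begin{theor}\label{t: main}
For every $p>2$ there is a constant $C_p$ such that, for all $N\geq1$ and every class $\F$ satisfying \eqref{eq: moment},
$$\Delta_N(\F)\leq C_p\Bigl(\frac{\sigma\tau_N}{\sqrt N}+\frac{\tau_N^2}{N}\log\Bigl(2+\frac{\tau_N}{\sigma}\Bigr)\Bigr).$$
\end{theor}

With $r:=\tau_N^2/\sigma^2$, this is the Bai--Yin rate $\sigma^2\sqrt{r/N}$ as soon as $N\geq r\log^2(2+r)$.
The logarithm in the second term cannot be removed in general (see Section~\ref{s: proof}). It does disappear if the points in the
Rademacher sums may be chosen adaptively. For a uniformly bounded class, let $\tau_*$ be the least number such that
\begin{equation}\label{eq: tau star}
\Exp\sup_{f\in\F}\Bigl|\sum_{t}\bigl(a_tf(x_t)-\Exp[a_tf(x_t)\,|\,\G_{t-1}]\bigr)\Bigr|\leq\tau_*\Bigl(\Exp\sum_t a_t^2\Bigr)^{1/2}
\end{equation}
for every finite filtration $(\G_t)$ and every adapted sequence $(a_t,x_t)\in\R\times\Omega$ with bounded $a_t$.
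This is a martingale type $2$ constant in the sense of Pisier \cite{P75}, and a relative of the sequential Rademacher complexity of
\cite{RST15}. Taking $a_t=\eps_t$ shows that $\tau_N\leq\tau_*$.

\begin{theor}\label{t: mart}
Under the assumptions of Theorem~\ref{t: main}, if $\F$ is uniformly bounded, then
$$\Delta_N(\F)\leq C_p\Bigl(\frac{\sigma\tau_N}{\sqrt N}+\frac{\tau_*^2}{N}\Bigr).$$
\end{theor}

A Banach space $E$ is {\it $(2,D)$-smooth} if $\|x+y\|^2+\|x-y\|^2\leq2\|x\|^2+2D^2\|y\|^2$ for all $x,y\in E$.
Hilbert spaces have $D=1$. For $q\geq2$, the space $L_q$ and the Schatten class $S_q$ have $D=\sqrt{q-1}$ \cite{BCL94}.

\begin{cor}\label{c: smooth}
Let $X$ be a random vector in a separable $(2,D)$-smooth space $E$, and let $\F$ be a subset of the unit ball of $E^*$
satisfying \eqref{eq: moment} with $p>2$.
\begin{enumerate}
\item[1)] If $\|X\|\leq R$ almost surely, then
$$\Delta_N(\F)\leq C_p\Bigl(\frac{\sigma DR}{\sqrt N}+\frac{D^2R^2}{N}\Bigr).$$
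\item[2)] If $\Exp\|X\|^p\leq\rho^p$ and $N\geq r:=D^2\rho^2/\sigma^2$, then for $p\neq4$
$$\Delta_N(\F)\leq C_p\Bigl(\frac{D^2}{N}\,\Exp\max_{i\leq N}\|X_i\|^2+\sigma^2\Bigl(\frac rN\Bigr)^{1-2/\min(p,4)}\Bigr).$$
For $p=4$, the same bound holds with the last summand multiplied by $\log(eN/r)$.
\end{enumerate}
\end{cor}

The first part is a Gu\'edon--Rudelson type inequality without the factor $\log N$. For $E=\ell_2^n$, it answers the question of
\cite{T18} in the affirmative, in expectation. In the isotropic Euclidean case one can take $r=n$ in the second part,
which then gives \eqref{eq: tikh} in expectation, with no logarithm for $p\neq4$.

\bigskip

We give two illustrations in which the index set is far from a Euclidean ball. The first concerns restricted isometries.

\begin{cor}\label{c: rip}
Let $p>2$ and $1\leq s\leq n$, and consider either of the following settings.
\begin{enumerate}
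\item[1)] $X$ is a random vector in $[-K,K]^n$, the set $T$ consists of the $s$-sparse unit vectors, and $d:=s\log(en/s)$.
\item[2)] $X$ is a random $n\times n$ matrix with $\|X\|_{2\to2}\leq K\sqrt n$, the set $T$ consists of the matrices of rank at most $s$
and unit Hilbert--Schmidt norm, and $d:=sn\log(en/s)$.
\end{enumerate}
If the class $\F=\{\langle\cdot,a\rangle:a\in T\}$ satisfies \eqref{eq: moment}, then
$\Delta_N(\F)\leq C_p\bigl(\sigma K\sqrt{d/N}+K^2d/N\bigr)$.
\end{cor}

For instance, $C\delta^{-2}s\log(en/s)$ independent rows, each consisting of $4$-wise independent signs, give
restricted isometry constant at most $\delta$ with probability $0.99$. For fixed $\delta$, this number of rows is optimal among all
matrices \cite{FPRU10}. For general bounded orthonormal systems, additional logarithms appear in the upper bounds \cite{HR15,BIK26},
and at least one of them is necessary \cite{BLLMR23}.

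The second illustration uses the fact that $\tau_N$ sees only the points which occur in the sample.

\begin{cor}\label{c: indep}
Let $X=(\xi_1,\dots,\xi_n)$ have independent centered coordinates with unit variances, $\Exp|\xi_j|^p\leq B$ for some $p>2$,
and $|\xi_j|\leq K$. Let $T$ be any subset of the unit sphere, and set
$$w:=\max_{k\leq N}\frac1{\sqrt k}\,\Exp\sup_{a\in T}\Bigl|\sum_{i=1}^k\eps_i\langle X_i,a\rangle\Bigr|+K\sqrt{\log(2N)}.$$
Then
$$\Exp\sup_{a\in T}\Bigl|\frac1N\sum_{i=1}^N\langle X_i,a\rangle^2-1\Bigr|
\leq C_p\Bigl(\frac{B^{1/p}w}{\sqrt N}+\frac{w^2\log(2+w)}{N}\Bigr).$$
\end{cor}

The truncation level $K$ appears explicitly only as a summand in $w$, whereas in the subgaussian estimates it multiplies the width of $T$.

\bigskip

As in \cite{ALPT10,MP14,T18}, we treat the large and the small values of $f(X_i)$ separately.
What is new is the way in which the function $g$ that attains the supremum is approximated. We reveal a random part of the sample points
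at which $g$ is large, and draw a second function from the conditional distribution of $g$. A Rademacher sum over a subsample forces
this function to be large at most of the points that were not revealed. At the same time, it carries little information about the sample.
This takes over the task of the Sparsifying Lemma of \cite{T18}, and it needs no linear structure.

Several of the underlying ideas come from earlier work. Predicting a function from a random subsample by conditioning goes back to
Haussler's packing lemma \cite{H95}. Drawing a second copy from a posterior distribution is the device used in the proof of the spread
lemma in \cite{MNSZ22}. Controlling a data-dependent choice by relative entropy is standard; see \cite{RZ20} and, for covariance matrices,
\cite{Z21}.

Section~\ref{s: prelim} contains notation and three standard lemmas, and Section~\ref{s: resampling} contains the Resampling Lemma.
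Large values are estimated in Section~\ref{s: large}, and small values in Section~\ref{s: small}.
In Section~\ref{s: proof} we prove the results stated above and discuss their optimality.

\section{Preliminaries}\label{s: prelim}

We write $[N]=\{1,\dots,N\}$ and $t_+=\max(t,0)$. The letter $C$ denotes universal constants, and $C_p$ denotes constants depending only
on $p$. Their values may change from line to line. We fix
$$\alpha:=\frac{p+2}{2}\in(2,p).$$
It is enough to consider finite classes $\F$ with $0<\tau_N<\infty$. We may assume that $0\in\F$, since adding this function changes none
of the parameters.

A {\it selection} is a random element $g$ of $\F$ which is a measurable function of $(\X,\eps)$.
A {\it $q$-subsample} of a (possibly random) set $A\subset[N]$ is obtained by keeping each element of $A$ independently with
probability $q$. A {\it conditional copy} of $g$ given a random element $U$ is a function $g'\in\F$ drawn from the conditional
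distribution of $g$ given $U$. Thus $(U,g')$ and $(U,g)$ have the same distribution.
Both operations always use new randomness, independent of everything defined before.

The first lemma combines the contraction principle with the bounded differences inequality.

\begin{lemma}[{\cite[Theorems~11.6 and~6.2]{BLM13}}]\label{l: rad}
Let $\varphi:\R\to\R$ be $1$-Lipschitz, $x\in\Omega^N$, $I\subset[N]$, and $Z:=\max_{f\in\F}\sum_{i\in I}\eps_i\varphi(f(x_i))$.
Then $\Exp Z\leq\tau(x)\sqrt{|I|}$. If also $|\varphi|\leq L$, then
$\Exp\exp(\lambda(Z-\Exp Z))\leq\exp(\lambda^2L^2|I|/2)$ for all $\lambda>0$.
\end{lemma}

The second is a form of the Donsker--Varadhan inequality.

\begin{lemma}\label{l: entropy}
Let $Y:=(\X,\eps)$, and let $W$ be a random element of a finite set, with conditional distribution $P_Y$ given $Y$.
Let $Q_Y$ be another probability measure on this set, depending measurably on $Y$, with $Q_Y(W)>0$ almost surely.
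If a function $\Psi$ satisfies $\Exp\sum_wQ_Y(w)e^{\Psi(Y,w)}\leq1$, then
$$\Exp\Psi(Y,W)\leq\Exp\log\frac{P_Y(W)}{Q_Y(W)}.$$
\end{lemma}
\begin{proof}
The expectation of $e^{\Psi(Y,W)}Q_Y(W)/P_Y(W)$ is at most one. Apply Jensen's inequality.
\end{proof}

We use it together with the following bound. Let $P$ be the law of a $q$-subsample of a fixed set $A$, and let $Q$ be the law of a
$\pi$-subsample of $[N]$, where $0<\pi\leq\min(q,1/2)$. Then $P(J)\leq q^{|J|}$ and $Q(J)\geq\pi^{|J|}e^{-2\pi N}$, so
\begin{equation}\label{eq: cost}
\log\frac{P(J)}{Q(J)}\leq|J|\log\frac q\pi+2\pi N.
\end{equation}

\begin{lemma}\label{l: max}
Let $\zeta_1,\dots,\zeta_N$ be independent non-negative variables, and let $b>0$ satisfy $b\geq4\,\Exp\max_i\zeta_i$. Then
$\Exp\sum_i\zeta_i\Ind_{\{\zeta_i>b\}}\leq b/3$.
\end{lemma}
\begin{proof}
The events that $i$ is the only index with $\zeta_i>b$ are disjoint, and $\Prob\{\max_j\zeta_j\leq b\}\geq3/4$. By independence,
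$\Exp\max_i\zeta_i\geq\frac34\sum_i\Exp\zeta_i\Ind_{\{\zeta_i>b\}}$.
\end{proof}

\section{Resampling a selected function}\label{s: resampling}

Suppose that $g$ is large on a set $A$ of sample points, and that we observe a subsample $J$ of $A$. A conditional copy $g'$ is
automatically large on $J$. If $g'$ were small on a substantial part of $A\setminus J$, it would distinguish $J$ from another subsample
of $A$. The Rademacher averages limit how well any function of the class can do this.

\begin{lemma}[Resampling Lemma]\label{l: resampling}
Let $g$ be a selection, $0\leq u<v$ and $0<q\leq1/2$. Let $A\subset[N]$ be a random set such that $|g(X_i)|>v$ for all $i\in A$,
and let $U$ be any random element. Draw a $q$-subsample $J$ of $A$, and then a conditional copy $g'$ of $g$ given
$(U,J,(X_i)_{i\in J})$. Then the set $M:=\{i\in A:|g'(X_i)|\leq u\}$ satisfies
$$\Exp|M|\leq\frac{\tau_N}{v-u}\sqrt{\frac{2\,\Exp|A|}{q}}.$$
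\end{lemma}
\begin{proof}
Generate $J$ in two steps. First take a $2q$-subsample $I$ of $A$. Then take new independent random signs $(\eta_i)$, and put
$J:=\{i\in I:\eta_i=-1\}$.

The triples $(g,J,(X_i)_{i\in J})$ and $(g',J,(X_i)_{i\in J})$ have the same distribution. Hence $|g'(X_i)|>v$ for all $i\in J$,
almost surely, and in particular $M\subset A\setminus J$. The $1$-Lipschitz function $\psi(t):=\min\{(v-|t|)_+,\,v-u\}$
is non-negative, vanishes for $|t|\geq v$, and equals $v-u$ for $|t|\leq u$. Therefore
$$(v-u)\,|I\cap M|\leq\sum_{i\in I\setminus J}\psi(g'(X_i))=\sum_{i\in I}\eta_i\psi(g'(X_i))
\leq\max_{f\in\F}\sum_{i\in I}\eta_i\psi(f(X_i)).$$
The signs $\eta_i$ are independent of $(\X,I)$. By Lemma~\ref{l: rad} and the Cauchy--Schwarz inequality, the expectation of the
right-hand side is at most
$$\Exp\bigl(\tau(\X)\sqrt{|I|}\bigr)\leq\tau_N\sqrt{2q\,\Exp|A|}.$$

On the other hand, $g'$ was drawn without looking at $I\setminus J$. So, conditionally on $(\X,\eps,U,A,J,g')$, each element of
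$A\setminus J$ belongs to $I$ with probability $q/(1-q)\geq q$. Thus $\Exp|I\cap M|\geq q\,\Exp|M|$, and the result follows.
\end{proof}

\section{Large values --- Counting and martingale estimates}\label{s: large}

In this section we assume \eqref{eq: moment} with $\sigma=1$. For a selection $g$ and $L>0$, put
$$\kappa(L):=\Exp\bigl|\{i\leq N:|g(X_i)|>L\}\bigr|.$$
For a fixed function, $\kappa(L)\leq NL^{-p}$. The next statement bounds the effect of choosing the function after seeing the sample.

\begin{prop}\label{p: count}
For every selection $g$ and every $L>0$,
$$\kappa(L)\leq C_p\bigl(NL^{-\alpha}+\tau_N^2L^{-2}\bigr).$$
\end{prop}
\begin{proof}
Since $\kappa(L)\leq N$, we may assume that $L\geq e$. Write $\kappa:=\kappa(L)$, $A:=\{i:|g(X_i)|>L\}$ and $q:=(p-\alpha)/(2p)$.
Let $J$ be a $q$-subsample of $A$, and let $g'$ be a conditional copy of $g$ given only $(J,(X_i)_{i\in J})$. Define
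$$M:=\{i\in A:|g'(X_i)|\leq L/2\},\qquad B:=\{i\in[N]\setminus J:|g'(X_i)|>L/2\}.$$
Then $A\subset J\cup M\cup B$. We have $\Exp|J|=q\kappa$, and Lemma~\ref{l: resampling} gives
$\Exp|M|\leq2\tau_NL^{-1}\sqrt{2\kappa/q}$.

To estimate $\Exp|B|$, we apply Lemma~\ref{l: entropy} to $W:=(J,g')$. Under the reference measure $Q_Y$, let $J$ be a
$qL^{-\alpha}$-subsample of $[N]$, and let $g'$ be drawn from $(J,(X_i)_{i\in J})$ by the same rule as before.
In this model the points $X_i$, $i\notin J$, are independent copies of $X$, conditionally on $(J,g')$.
So, with $\lambda:=(p-\alpha)\log L$, the expectation of $e^{\lambda|B|}$ in this model is at most
$$\bigl(1+e^\lambda(2/L)^p\bigr)^N\leq\exp(2^pNL^{-\alpha}).$$
The factors corresponding to $g'$ cancel in $P_Y/Q_Y$. Hence Lemma~\ref{l: entropy} and \eqref{eq: cost} give
$$\lambda\,\Exp|B|\leq q\kappa\,\alpha\log L+(2^p+1)NL^{-\alpha}.$$
Since $q+q\alpha/(p-\alpha)=1/2$, adding the three estimates yields
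$$\kappa\leq\frac\kappa2+\frac{2\tau_N}{L}\sqrt{\frac{2\kappa}{q}}+C_pNL^{-\alpha}.$$
Solving for $\kappa$ completes the proof.
\end{proof}

Summing Proposition~\ref{p: count} over dyadic values of $L$ produces the logarithm in Theorem~\ref{t: main}.
To avoid it, we treat all levels at once. We reveal the points one at a time, starting from the highest level, and use the conditional
expectation of $g$ in place of a conditional copy.

\begin{prop}\label{p: mart}
Let $\F$ be uniformly bounded. For every selection $g$ and every $L_0\geq1$,
$$\Exp\sum_{i=1}^Ng(X_i)^2\Ind_{\{|g(X_i)|>L_0\}}\leq C_p\bigl(\tau_*^2+NL_0^{2-\alpha}\bigr).$$
\end{prop}
\begin{proof}
Put $\gamma:=(p+\alpha)/(2p)<1$. Choose $L_{\min}\geq4$, depending only on $p$, such that
\begin{equation}\label{eq: gamma}
\alpha\log L+\log2\leq\gamma p\log(L/2)\quad\mbox{for all }L\geq L_{\min}.
\end{equation}
The values with $|g(X_i)|\leq L_{\min}$ contribute at most $NL_{\min}^2$, so we may assume that $L_0\geq L_{\min}$.
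The class $-\F$ has the same parameters as $\F$, so it suffices to treat the positive values of $g$.
Let $L_l:=2^lL_0$ for $l=0,\dots,m$, where $m$ is so large that $2L_m$ bounds the class. Put
$$A_l:=\{i:L_l<g(X_i)\leq2L_l\},\qquad S:=\sum_{l=0}^mL_l^2\,\Exp|A_l|.$$
The positive values contribute at most $4S$.

Order the pairs $t=(l,i)$ by decreasing $l$, and within each level by increasing $i$. Let $\xi_t:=\Ind_{\{i\in A_l\}}$.
Let $x_t:=X_i$ if $\xi_t=1$, and let $x_t$ be a fixed point of $\Omega$ otherwise. Denote by $(\G_t)$ the filtration generated by
$(\xi_t,x_t)$, and by $t-1$ the predecessor of $t$. The function
$$\bar g_t:=\sum_{f\in\F}\Prob\{g=f\,|\,\G_{t-1}\}\,f$$
is the value, at the data revealed before $t$, of a fixed measurable map into the convex hull of $\F$.
Every function in this convex hull satisfies \eqref{eq: moment}. Define
$$\beta_t:=\xi_t\Ind_{\{\bar g_t(x_t)>L_l/2\}},\qquad a_t:=L_l(\xi_t-\beta_t),\qquad b_l:=\Exp\sum_{i=1}^N\beta_{(l,i)}.$$
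So $\beta_t$ marks the points of $A_l$ which were predicted by the earlier data. We estimate the two kinds of points separately.

{\it Points which were not predicted.} The sequence $(a_t,x_t)$ is adapted. Let
$Z(f):=\sum_t\bigl(a_tf(x_t)-\Exp[a_tf(x_t)\,|\,\G_{t-1}]\bigr)$. Conditioning on $\G_{t-1}$ gives
$$\Exp\sum_{f\in\F}\Ind_{\{g=f\}}\Exp[a_tf(x_t)\,|\,\G_{t-1}]=\Exp\,a_t\bar g_t(x_t).$$
Whenever $a_t\neq0$, we have $g(x_t)-\bar g_t(x_t)\geq L_l/2=a_t/2$. Therefore
$$\frac12\,\Exp\sum_ta_t^2\leq\Exp\sum_ta_t\bigl(g(x_t)-\bar g_t(x_t)\bigr)=\Exp Z(g)
\leq\tau_*\Bigl(\Exp\sum_ta_t^2\Bigr)^{1/2},$$
by \eqref{eq: tau star}. This means that
\begin{equation}\label{eq: good}
S-\sum_{l=0}^mL_l^2b_l=\Exp\sum_ta_t^2\leq4\tau_*^2.
\end{equation}

{\it Points which were predicted.} Put $\lambda_l:=p\log(L_l/2)\geq1$, fix $j\in\{0,\dots,m\}$, and consider
$$\Psi:=\sum_{l\geq j}\Bigl(\lambda_l\sum_{i=1}^N\beta_{(l,i)}-|A_l|\log2\Bigr).$$
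Using the maps which define $\bar g_t$, we regard $\Psi$ as a function of $\X$ and of an arbitrary family $(A_l)_{l\geq j}$ of disjoint sets.
If the sets are not disjoint, we put $\Psi:=-\infty$. For deterministic disjoint sets, each revealed point is independent of those revealed
before it. So at a step with $\xi_t=1$, the conditional expectation of $e^{\lambda_l\beta_t}$ given the past is at most
$1+e^{\lambda_l}(2/L_l)^p=2$. Hence $\Exp e^\Psi\leq1$ for every deterministic family.

Apply Lemma~\ref{l: entropy} to $W:=(A_l)_{l\geq j}$. Under the reference measure, let these sets be independent
$L_l^{-\alpha}$-subsamples of $[N]$. By \eqref{eq: cost} with $q=1$, and by \eqref{eq: gamma},
$$\sum_{l\geq j}\lambda_lb_l\leq\sum_{l\geq j}\bigl((\alpha\log L_l+\log2)\,\Exp|A_l|+2NL_l^{-\alpha}\bigr)
\leq\sum_{l\geq j}\bigl(\gamma\lambda_l\,\Exp|A_l|+2NL_l^{-\alpha}\bigr).$$
The numbers $w_l:=L_l^2/\lambda_l$ increase with $l$, because $L_0\geq4$. Multiply the last inequality by $w_j-w_{j-1}$,
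where $w_{-1}:=0$, and sum over $j$. We obtain
$$\sum_{l=0}^mL_l^2b_l\leq\gamma S+2N\sum_{l=0}^mL_l^{2-\alpha}\leq\gamma S+C_pNL_0^{2-\alpha}.$$
Together with \eqref{eq: good}, this gives $(1-\gamma)S\leq4\tau_*^2+C_pNL_0^{2-\alpha}$.
\end{proof}

\section{Small values --- A localized contraction principle}\label{s: small}

For $L>0$, define
$$\phi_L(t):=\min\{(|t|-L)_+,\,L\}.$$
This function is $1$-Lipschitz, takes values in $[0,L]$, and vanishes on $[-L,L]$. A direct integration shows that
\begin{equation}\label{eq: layers}
t^2=4\int_0^\infty\phi_L(t)\,dL.
\end{equation}
The contraction principle bounds the Rademacher average of $\phi_L\circ\F$ by $\tau_N\sqrt N$. We need to replace $N$ by the number of
points at which the selected function is large, although the location of these points depends on the signs.
No moment assumption is used in this section.

\begin{prop}\label{p: local}
Let $g$ be a selection, $L>0$ and $0<k\leq N$. If $\kappa(L/2)\leq k$, then
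$$\Exp\sum_{i=1}^N\eps_i\phi_L(g(X_i))\leq C\tau_N\sqrt{k\log\frac{eN}{k}}.$$
\end{prop}
\begin{proof}
We cover the set $\{i:|g(X_i)|>L\}$ by disjoint sets $H_1,H_2,\dots$ whose expected sizes decrease geometrically, and which carry little
information about $\eps$. Put
$$u_j:=L-\frac{L}{2(j+1)},\qquad d_j:=u_j-u_{j-1}=\frac{L}{2j(j+1)},\qquad k_j:=4^{-j}k.$$
Let $q_j:=32\tau_N^2/(d_j^2k_{j-1})$ if this number is at most $1/2$, and $q_j:=1$ otherwise. In both cases
\begin{equation}\label{eq: qj}
q_jk_{j-1}\leq64\,\tau_N^2/d_j^2.
\end{equation}
Let $j_0$ be the first index with $q_{j_0}=1$. It exists since $d_j^2k_{j-1}\to0$.

{\it Construction of the sets.} Given $H_1,\dots,H_j$, write
$$V_j:=[N]\setminus(H_1\cup\dots\cup H_j),\qquad A_j:=\{i\in V_j:|g(X_i)|>u_j\}.$$
We shall ensure that $\Exp|A_j|\leq k_j$. For $j=0$ this is the assumption.

At step $j\leq j_0$, let $A:=\{i\in V_{j-1}:|g(X_i)|>u_j\}\subset A_{j-1}$. Draw a $q_j$-subsample $J_j$ of $A$, and then a conditional copy
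$g'$ of $g$ given $(\X,J_1,H_1,\dots,J_{j-1},H_{j-1},J_j)$. Define
$$H_j:=\{i\in V_{j-1}:|g'(X_i)|>u_{j-1}\}.$$
The triples $(\X,V_{j-1},g')$ and $(\X,V_{j-1},g)$ have the same distribution, so
\begin{equation}\label{eq: Hj}
\Exp|H_j|=\Exp|A_{j-1}|\leq k_{j-1}.
\end{equation}
Further, $A_j=\{i\in A:|g'(X_i)|\leq u_{j-1}\}$. If $j<j_0$, Lemma~\ref{l: resampling} gives
$$\Exp|A_j|\leq\frac{\tau_N}{d_j}\sqrt{\frac{2k_{j-1}}{q_j}}=k_j.$$
If $j=j_0$, then $J_j=A$, so $|g'(X_i)|>u_j$ for all $i\in A$, and $A_j=\emptyset$. Since $u_{j_0}<L$, the disjoint sets
$H_1,\dots,H_{j_0}$ contain all indices with $\phi_L(g(X_i))\neq0$. Consequently,
\begin{equation}\label{eq: split}
\sum_{i=1}^N\eps_i\phi_L(g(X_i))\leq\sum_{j=1}^{j_0}Z(H_j),\quad\mbox{where}\quad
Z(H):=\max_{f\in\F}\sum_{i\in H}\eps_i\phi_L(f(X_i)).
\end{equation}

{\it Estimate of $\Exp Z(H_j)$.} We apply Lemma~\ref{l: entropy} to $W:=(J_1,H_1,\dots,J_j,H_j)$.
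Under the reference measure, let each $J_m$ be a $\pi_m$-subsample of $[N]$, where $\pi_m:=q_mk_{m-1}/(2N)$.
Let each $H_m$ be generated from $\X$ and the preceding sets by the same rule as above. This reference measure depends on $\X$,
but not on $\eps$. The factors corresponding to the sets $H_m$ cancel in $P_Y/Q_Y$. Since $\Exp|J_m|\leq q_mk_{m-1}$,
the bounds \eqref{eq: cost} and \eqref{eq: qj} give
$$\Exp\log\frac{P_Y(W)}{Q_Y(W)}\leq\sum_{m=1}^jq_mk_{m-1}\log\frac{2eN}{k_{m-1}}
\leq Cj^6\,\frac{\tau_N^2}{L^2}\log\frac{eN}{k}=:h_j.$$
For $\lambda>0$, take
$$\Psi:=\lambda\Bigl(Z(H_j)-\tau(\X)\sqrt{|H_j|}\Bigr)-\frac{\lambda^2L^2|H_j|}{2}.$$
By Lemma~\ref{l: rad}, $\Exp_\eps e^\Psi\leq1$ for every fixed value of $(\X,W)$, so the hypothesis of Lemma~\ref{l: entropy} holds.
Using \eqref{eq: Hj} and the Cauchy--Schwarz inequality, we get
$$\Exp Z(H_j)\leq\tau_N\sqrt{k_{j-1}}+\frac{\lambda L^2k_{j-1}}{2}+\frac{h_j}{\lambda}.$$
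Optimizing over $\lambda$ gives
$$\Exp Z(H_j)\leq\tau_N\sqrt{k_{j-1}}+L\sqrt{2k_{j-1}h_j}\leq Cj^32^{-j}\,\tau_N\sqrt{k\log\frac{eN}{k}}.$$
Summing over $j$ in \eqref{eq: split} proves the statement.
\end{proof}

\section{Proofs of the main results}\label{s: proof}

\begin{proof}[Proof of Theorems~\ref{t: main} and~\ref{t: mart}]
By homogeneity, we assume that $\sigma=1$. Put
$$\Rad_N:=\Exp\max_{f\in\F}\sum_{i=1}^N\eps_if(X_i)^2.$$
Since $0\in\F$, symmetrization gives $N\Delta_N(\F)\leq4\Rad_N$. We prove both estimates with $\Rad_N/N$ in place of $\Delta_N(\F)$.
Let $g$ be a selection attaining the maximum, and let
$$L_0:=\max\bigl\{1,(N/\tau_N^2)^{1/(\alpha-2)}\bigr\}.$$
Then $\tau_N^2L^{-2}\leq NL^{-\alpha}$ for $1<L\leq L_0$, and the reverse inequality holds for $L\geq L_0$.
By Proposition~\ref{p: count} and the trivial bound $\kappa\leq N$,
\begin{align}
\kappa(L/2)&\leq N\theta(L),\quad\theta(L):=\min(1,C_pL^{-\alpha}),&&\mbox{for }0<L\leq L_0,\label{eq: low}\\
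\kappa(L)&\leq C_p\tau_N^2L^{-2}&&\mbox{for }L\geq L_0.\label{eq: high}
\end{align}
Split the integral \eqref{eq: layers} at $L_0$. The part over $(L_0,\infty)$ contributes at most $t^2\Ind_{\{|t|>L_0\}}$.
To the other part we apply Proposition~\ref{p: local} and \eqref{eq: low}. This gives
$$\Rad_N\leq C\tau_N\sqrt N\int_0^\infty\sqrt{\theta(L)\log\frac{e}{\theta(L)}}\,dL+\Lambda,
\qquad\Lambda:=\Exp\sum_{i=1}^Ng(X_i)^2\Ind_{\{|g(X_i)|>L_0\}}.$$
The integral is finite and depends only on $p$, because $\alpha>2$. It remains to bound $\Lambda$.

We have $NL_0^{2-\alpha}\leq\tau_N^2\leq\tau_*^2$. So Proposition~\ref{p: mart} gives $\Lambda\leq C_p\tau_*^2$, which proves
Theorem~\ref{t: mart}.

For Theorem~\ref{t: main}, put $\zeta_i:=\max_{f\in\F}f(X_i)^2$. Taking singletons in the definition of $\tau$ shows that
$\Exp\max_i\zeta_i\leq\tau_N^2$. By Lemma~\ref{l: max}, the values with $|g(X_i)|>2\tau_N$ contribute at most $\frac43\tau_N^2$ to $\Lambda$.
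The remaining values lie in at most $C\log(2+\tau_N)$ intervals $(L,2L]$ with $L\geq L_0$. By \eqref{eq: high}, each interval contributes at
most $4L^2\kappa(L)\leq C_p\tau_N^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c: smooth}]
If $x\in E$ and $y$ is a centered random vector, then $\Exp\|x-y\|^2\geq\|x\|^2$. So smoothness gives
$\Exp\|x+y\|^2\leq\|x\|^2+2D^2\Exp\|y\|^2$. By induction, martingale differences $y_t$ in $E$ satisfy
$\Exp\|\sum_ty_t\|^2\leq2D^2\sum_t\Exp\|y_t\|^2$. Take $y_t:=a_tx_t-\Exp[a_tx_t\,|\,\G_{t-1}]$, with $\Omega$ the ball of radius $R$.
This shows that $\tau_*\leq3DR$, and the first part follows from Theorem~\ref{t: mart}.

For the second part, given a measurable set $\Omega'\subset E$, put
$$\Rad(\Omega'):=\Exp\max_{f\in\F}\sum_{i=1}^N\eps_if(X_i)^2\Ind_{\{X_i\in\Omega'\}}.$$
This quantity is subadditive over disjoint sets, and $N\Delta_N(\F)\leq4\Rad(E)$. Suppose that $\Omega'$ lies in the ball of radius $R$, and that
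$\pi:=\Prob\{X\in\Omega'\}>0$. Conditionally on the set of indices $i$ with $X_i\in\Omega'$, the corresponding points are independent and
identically distributed. They satisfy \eqref{eq: moment} with $\sigma\pi^{-1/p}$ in place of $\sigma$, and their expected number is $\pi N$.
The bound on $\Rad_N$ proved above therefore gives
\begin{equation}\label{eq: piece}
\Rad(\Omega')\leq C_p\bigl(\sigma\pi^{1/2-1/p}\sqrt N\,DR+D^2R^2\bigr).
\end{equation}

Let $m\geq0$ be the integer with $2^{mp}\leq N/r<2^{(m+1)p}$, and let $b:=2(\Exp\max_i\|X_i\|^2)^{1/2}$.
Put $\Omega_0:=\{\|x\|\leq\rho\}$, and $\Omega_j:=\{2^{j-1}\rho<\|x\|\leq2^j\rho\}$ for $1\leq j\leq m$.
Then $\Prob\{X\in\Omega_j\}\leq2^{-(j-1)p}$. Since $D\rho=\sigma\sqrt r$ and $2^{jp}\leq N/r$, the bound \eqref{eq: piece} yields
$$\Rad(\Omega_j)\leq C_p\sigma^2\bigl(2^{j(2-p/2)}\sqrt{rN}+4^jr\bigr)\leq C_p\sigma^2\,2^{j(2-p/2)}\sqrt{rN}.$$
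The sum over $j\leq m$ is at most $C_p\sigma^2N(r/N)^{1-2/\min(p,4)}$, with an additional factor $m+1$ when $p=4$.

The set $\{2^m\rho<\|x\|\leq b\}$ has probability at most $2^pr/N$. By \eqref{eq: piece} and the inequality of arithmetic and geometric means,
it contributes at most $C_p\bigl(\sigma^2N(r/N)^{1-2/p}+D^2b^2\bigr)$. The rest of the space lies in $\{\|x\|>b\}$, and by
Lemma~\ref{l: max} it contributes at most $b^2/3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c: rip}]
Let $q:=2+\log(n/s)$, so that $(n/s)^{1/q}\leq e$. Take $E=\ell_q^n$ in the first setting, and $E=S_q$ in the second.
In both cases $D^2=\log(en/s)$, and the elements of $T$ have norm at most $s^{1/2-1/q}$ in $E^*$.
The norm of $X$ in $E$ is at most $Kn^{1/q}$ in the first setting, and at most $Kn^{1/2+1/q}$ in the second.
Apply the first part of Corollary~\ref{c: smooth} to the vector $s^{1/2-1/q}X$ and the functionals $s^{1/q-1/2}a$, $a\in T$.
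Here $DR\leq eK\sqrt d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c: indep}]
By Rosenthal's inequality, \eqref{eq: moment} holds with $\sigma=C_pB^{1/p}\geq1$. For $|I|=k$, the function
$$h_I(x):=k^{-1/2}\,\Exp_\eps\sup_{a\in T}\Bigl|\sum_{i\in I}\eps_i\langle x_i,a\rangle\Bigr|$$
is convex. It is also $k^{-1/2}$-Lipschitz in the Euclidean metric of $\R^{nk}$, because
$\Exp_\eps\|\sum_i\eps_iz_i\|\leq(\sum_i\|z_i\|^2)^{1/2}$. The concentration inequality for convex Lipschitz functions of independent bounded
variables \cite[Theorem~6.10]{BLM13} gives
$$\Prob\{h_I(\X)>\Exp h_I(\X)+u\}\leq\exp\bigl(-ku^2/(8K^2)\bigr),\qquad u>0.$$
There are at most $N^k$ sets of cardinality $k$. So, for every $v>0$, with probability at least $1-e^{-v}$,
$$\tau(\X)\leq\max_I\Exp h_I(\X)+K\sqrt{8(\log(2N)+v)}.$$
Hence $\tau_N\leq Cw$, and Theorem~\ref{t: main} applies.
\end{proof}

\bigskip

We finish with three remarks on optimality.

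First, both theorems fail for $p=2$. Let $X$ be uniformly distributed on the vectors $\pm\sqrt n\,e_j$, $j\leq n$, and let $\F$ be the Euclidean
ball. Then $\sigma=1$, and $\tau_N$ and $\tau_*$ are of order $\sqrt n$. For $N$ of order $n\log^2n$, the bounds would be of order $\sqrt{n/N}$.
But the largest deviation among the $n$ multinomial counts makes $\Delta_N(\F)$ of order $\sqrt{n\log n/N}$.

Second, the leading term cannot in general be replaced by anything smaller than $\sigma$ times the error of the linear problem.
Adding the functions $f+\sigma$ to the class at most doubles $\sigma$, and increases $\tau_N$ by at most $\sigma$.
Since $(f+\sigma)^2-f^2=2\sigma f+\sigma^2$, the enlarged class $\F'$ satisfies
$$\Delta_N(\F')\geq\sigma\,\Exp\sup_{f\in\F}\Bigl|\frac1N\sum_{i=1}^Nf(X_i)-\Exp f(X)\Bigr|.$$

Third, the logarithm in Theorem~\ref{t: main} is needed. Let $X$ be uniform on a set of $\lceil N^{2p}\rceil$ points, and let $\F$ consist of
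the functions $\sum_{j=1}^Nj^{-1/2}\Ind_{\{\omega_j\}}$ with distinct $\omega_1,\dots,\omega_N$. Then \eqref{eq: moment} holds with
$\sigma=N^{-1/2}$. With probability at least $1-N^{-2}$ the sample points are distinct. In that case $\tau(\X)\leq2$, while
$\sup_f\sum_if(X_i)^2\geq\log N$. Always $1\leq\tau(\X)\leq\sqrt N$, so $1\leq\tau_N^2\leq5$. Thus, for large $N$, both sides of the
inequality in Theorem~\ref{t: main} are of order $(\log N)/N$, whereas its first term is of order $1/N$.

In a Banach space with Rademacher type $2$ constant $T_2$, we have $\tau(x)\leq T_2\max_i\|x_i\|$. So Theorem~\ref{t: main} extends the first
part of Corollary~\ref{c: smooth} to such spaces, up to a logarithm in the second term. The last example does not show that this
logarithm is needed there, and we leave the question open.

\begin{problem}
Does the first part of Corollary~\ref{c: smooth} hold in every separable Banach space of type $2$, with $T_2$ in place of $D$?
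\end{problem}

\begin{thebibliography}{99}

\bibitem{AZ26}
P. Abdalla, N. Zhivotovskiy, Covariance estimation: optimal dimension-free guarantees for adversarial corruption and heavy tails,
J. Eur. Math. Soc. {\bf 28} (2026), 1809--1847.

\bibitem{ALPT10}
R. Adamczak, A.E. Litvak, A. Pajor, N. Tomczak-Jaegermann, Quantitative estimates of the convergence of the empirical covariance matrix
in log-concave ensembles, J. Amer. Math. Soc. {\bf 23} (2010), 535--561.

\bibitem{BCL94}
K. Ball, E.A. Carlen, E.H. Lieb, Sharp uniform convexity and smoothness inequalities for trace norms,
Invent. Math. {\bf 115} (1994), 463--482.

\bibitem{BLLMR23}
J. B{\l}asiok, P. Lopatto, K. Luh, J. Marcinek, S. Rao, An improved lower bound for sparse reconstruction from subsampled Walsh matrices,
Discrete Anal. (2023).

\bibitem{BLM13}
S. Boucheron, G. Lugosi, P. Massart, {\it Concentration inequalities}, Oxford University Press, 2013.

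\bibitem{BIK26}
W. Burstein, A. Iosevich, B. Krause, Fourier ratio and restricted isometry via entropic descent, arXiv:2609.22568.

\bibitem{D15}
S. Dirksen, Tail bounds via generic chaining, Electron. J. Probab. {\bf 20} (2015), no.~53.

\bibitem{FPRU10}
S. Foucart, A. Pajor, H. Rauhut, T. Ullrich, The Gelfand widths of $\ell_p$-balls for $0<p\leq1$,
J. Complexity {\bf 26} (2010), 629--640.

\bibitem{GLPT17}
O. Gu\'edon, A.E. Litvak, A. Pajor, N. Tomczak-Jaegermann, On the interval of fluctuation of the singular values of random matrices,
J. Eur. Math. Soc. {\bf 19} (2017), 1469--1505.

\bibitem{GR07}
O. Gu\'edon, M. Rudelson, $L_p$-moments of random vectors via majorizing measures, Adv. Math. {\bf 208} (2007), 798--823.

\bibitem{H95}
D. Haussler, Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension,
J. Combin. Theory Ser. A {\bf 69} (1995), 217--232.

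\bibitem{HR15}
I. Haviv, O. Regev, The restricted isometry property of subsampled Fourier matrices, arXiv:1507.01768.

\bibitem{JMSW24}
M. Jirak, S. Minsker, Y. Shen, M. Wahl, Concentration and moment inequalities for sums of independent heavy-tailed random matrices,
arXiv:2407.12948.

\bibitem{KL17}
V. Koltchinskii, K. Lounici, Concentration inequalities and moment bounds for sample covariance operators,
Bernoulli {\bf 23} (2017), 110--133.

\bibitem{LT91}
M. Ledoux, M. Talagrand, {\it Probability in Banach spaces}, Springer, 1991.

\bibitem{M16}
S. Mendelson, Upper bounds on product and multiplier empirical processes, Stochastic Process. Appl. {\bf 126} (2016), 3652--3680.

\bibitem{MPT07}
S. Mendelson, A. Pajor, N. Tomczak-Jaegermann, Reconstruction and subgaussian operators in asymptotic geometric analysis,
Geom. Funct. Anal. {\bf 17} (2007), 1248--1282.

\bibitem{MP14}
S. Mendelson, G. Paouris, On the singular values of random matrices, J. Eur. Math. Soc. {\bf 16} (2014), 823--834.

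\bibitem{MNSZ22}
E. Mossel, J. Niles-Weed, N. Sun, I. Zadik, A second moment proof of the spread lemma, arXiv:2209.11347.

\bibitem{P75}
G. Pisier, Martingales with values in uniformly convex spaces, Israel J. Math. {\bf 20} (1975), 326--350.

\bibitem{RST15}
A. Rakhlin, K. Sridharan, A. Tewari, Sequential complexities and uniform martingale laws of large numbers,
Probab. Theory Related Fields {\bf 161} (2015), 111--153.

\bibitem{R99}
M. Rudelson, Random vectors in the isotropic position, J. Funct. Anal. {\bf 164} (1999), 60--72.

\bibitem{RZ20}
D. Russo, J. Zou, How much does your data exploration overfit? Controlling bias via information usage,
IEEE Trans. Inform. Theory {\bf 66} (2020), 302--323.

\bibitem{SST10}
N. Srebro, K. Sridharan, A. Tewari, Optimistic rates for learning with a smooth loss, arXiv:1009.3896.

\bibitem{SV13}
N. Srivastava, R. Vershynin, Covariance estimation for distributions with $2+\varepsilon$ moments,
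Ann. Probab. {\bf 41} (2013), 3081--3111.

\bibitem{T18}
K. Tikhomirov, Sample covariance matrices of heavy-tailed distributions, Int. Math. Res. Not. IMRN (2018), no.~20, 6254--6289.
arXiv:1606.03557.

\bibitem{Z21}
N. Zhivotovskiy, Dimension-free bounds for sums of independent matrices and simple tensors via the variational principle,
arXiv:2108.08198.

\end{thebibliography}
\end{document}
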